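\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\pa}[1]{\overleftarrow{#1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\ $\Box$\medskip}

\begin{document}

\centerline{\Large\bf The R\'enyi dimensions of transient random walks}
\medskip
\centerline{\Large\bf in random environment on a Galton--Watson tree}
\bigskip\bigskip

{\leftskip=1.5truecm \rightskip=1.5truecm \small
\noindent{\slshape\bfseries Summary.} Let $\mu$ be the harmonic measure of a
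transient random walk in random environment on a Galton--Watson tree. Without
any ellipticity assumption, we find the exponential rate of
$\sum_{|x|=n}\mu(x)^s$ for every $s>0$, and the Hausdorff dimension of the sets
of thick rays. For the $\lambda$-biased walk, we prove that every R\'enyi
dimension of finite positive order increases strictly with $\lambda$, on the
whole transient range and for every non-constant offspring number with finite
mean. The monotonicity fails when the weights are random.
\par}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\subsection{Random walk in random environment}

Let $\nu$ be a random variable with values in $\{1,2,\dots\}$, and let
$V=(A_1,\dots,A_\nu)$ be a random vector of positive numbers. We write $q_k$ for
the probability that $\nu=k$, and $f(z):=\sum_kq_kz^k$. We suppose that $q_1<1$
and that $m:=f'(1)<\infty$. The joint law is otherwise arbitrary.

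Starting from a root $e$, give each vertex $x$ an independent copy
$V(x)=(A(x_i),\,i\le\nu(x))$ of $V$, and $\nu(x)$ children $x_i$. This produces a
marked Galton--Watson tree $\T$. Expectation with respect to its law is denoted
by $\E$. We write $|x|$ for the generation of $x$, $\pa x$ for its parent,
$\T_x$ for the subtree rooted at $x$, and $x\le y$ if $y\in\T_x$. An extra vertex
$\pa e$ serves as the parent of the root. Under $P^x_\omega$, the walk $(X_n)$
starts from $x$ and has the transition probabilities $\omega(\pa e,e)=1$ and
\[
\omega(y,y_i)=\frac{A(y_i)}{1+\sum_jA(y_j)},\qquad
\omega(y,\pa y)=\frac1{1+\sum_jA(y_j)},\qquad y\in\T.
\]
Let $T_x$ be the hitting time of $x$. We always assume that the walk is almost
surely transient. The following condition ensures this.

\medskip
\noindent{\bf Theorem A (Lyons and Pemantle \cite{LP92})} {\it Suppose that the
$A_i$ are independent of $\nu$ and are i.i.d.\ copies of a variable $A$ bounded
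away from $0$ and $\infty$. If $\inf_{t\in[0,1]}\E[A^t]>1/m$, the walk is
transient.}
\medskip

For bounded weights, A\"id\'ekon \cite{Aid08} determined how fast the transient
walk escapes. We ask where it escapes. The walk converges to a ray
$\xi=(\xi_n)_{n\ge0}$ of the boundary $\partial\T$, and the law $\mu$ of this ray
under $P_\omega^e$ is the harmonic measure. We denote by $\mu(x)$ the mass of the
rays through $x$. Two rays which separate at generation $n$ are at distance
$\ee^{-n}$.

The behaviour of $\mu$ along a typical ray is known: $-\frac1n\ln\mu(\xi_n)$
converges to a constant, which is the Hausdorff dimension of $\mu$. This is due
to Lyons, Pemantle and Peres \cite{LPP95,LPP96} for constant weights, and to
Rousselin \cite{Rou17} in random environment. To our knowledge, the atypical
rays and the sums $\sum_{|x|=n}\mu(x)^s$ have not been described.

A basic estimate of \cite[Lemma 2.1]{Aid08} says that the mean number of
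vertices visited in a generation stays bounded. We extend this first moment to
all orders. For $s\ge0$, let
\begin{equation}\label{defPsi}
p(x):=P^e_\omega(T_x<T_{\pa e}),\qquad
a_n(s):=\E\Big[\sum_{|x|=n}p(x)^s\Big],\qquad
\Psi(s):=\lim_{n\to\infty}\frac1n\ln a_n(s).
\end{equation}
The limit exists by Lemma \ref{basic}. When $s$ is an integer, $a_n(s)$ is the
mean number of vertices of generation $n$ reached by each of $s$ independent
walks killed at $\pa e$. Define
\[
\Phi(s):=s\inf_{0<r\le s}\frac{\Psi(r)}r,\qquad
\alpha_*:=-\inf_{r>0}\frac{\Psi(r)}r,\qquad
\Psi^*(\alpha):=\inf_{s\ge0}\{\alpha s+\Psi(s)\}.
\]

\begin{theorem}\label{general}
Almost surely, the following statements hold.

{\rm (a)} For every $s>0$,
\[
\lim_{n\to\infty}\frac1n\ln\sum_{|x|=n}\mu(x)^s=\Phi(s),\qquad\text{and}\qquad
\lim_{n\to\infty}\frac1n\ln\max_{|x|=n}\mu(x)=-\alpha_*.
\]

{\rm (b)} The two sets of thick rays
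\[
\Big\{\xi:\ \limsup_{n\to\infty}\frac{-\ln\mu(\xi_n)}n\le\alpha\Big\},\qquad
\Big\{\xi:\ \liminf_{n\to\infty}\frac{-\ln\mu(\xi_n)}n\le\alpha\Big\}
\]
have Hausdorff dimension $\Psi^*(\alpha)$ for every $\alpha>\alpha_*$, and are
empty for every $\alpha<\alpha_*$.
\end{theorem}

The R\'enyi dimensions of $\mu$ are therefore the constants
$D(s):=\Phi(s)/(1-s)$ for $s\ne1$, and $D(\infty):=\alpha_*$. As usual, $D(1)$
stands for the Hausdorff dimension of $\mu$.

The form of $\Phi$ is familiar from multiplicative cascades; see Molchan
\cite{Mol} and Attia and Barral \cite{AB}. Harmonic measure is not such a
cascade, since the mass of each vertex depends on the whole tree. The function
$\Psi$ is an analogue of the fractional moment exponent used by Aizenman and
Warzel \cite{AW} for random operators on trees.

\subsection{Biased random walk}

When all the weights equal $1/\lambda$, we get the $\lambda$-biased random walk,
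which is transient for $0<\lambda<m$. We then write $\Psi_\lambda$ and
$D_\lambda$. Lyons, Pemantle and Peres \cite{LPP97} asked how this walk depends
on $\lambda$. One of their questions concerns the speed, for which we refer to
\cite{BFS,Aid14,Sch}. Another, restated by Lin \cite[Question 1]{Lin}, is whether
the Hausdorff dimension $D_\lambda(1)$ is nondecreasing. Lin proved that it
exceeds its limit at $\lambda=0$. His proof relies on the next result, where
$\beta$ is the probability that the walk never visits $\pa e$, and
$C:=\beta/(1-\beta)$.

\medskip
\noindent{\bf Theorem B (Lin \cite[Sections 2, 4, 5]{Lin}; see also Rousselin
\cite{Rou18})} {\it Suppose that $\nu$ is not constant and that $0<\lambda<m$.
Then $\E[\ln(1/\beta)]<\infty$. Let
\[
\varrho(y):=\E\Big[\frac{\beta y}{\lambda-1+\beta+y}\Big],\qquad y>0,
\]
and give $\T$ the law whose density is proportional to $\varrho(\lambda C)$.
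Under this law, the subtrees along the harmonic ray form a stationary ergodic
sequence, and the mean of $\ln(\lambda(1+C))$ equals $D_\lambda(1)$.}
\medskip

The Hausdorff dimension only sees typical rays. Our main result shows that the
whole function $\Psi_\lambda$ moves monotonically. Note that
$\Psi_\lambda(0)=\ln m$ and $\Psi_\lambda(1)=0$ for every $\lambda$.

\begin{theorem}\label{main}
Suppose that $\nu$ is not constant. On $(0,m)$, the function
$\lambda\mapsto\Psi_\lambda(s)$ is strictly increasing if $0<s<1$, and strictly
decreasing if $s>1$.
\end{theorem}

\begin{theorem}\label{renyi}
Suppose that $\nu$ is not constant. For every $s\in(0,\infty)$, the R\'enyi
dimension $D_\lambda(s)$ is strictly increasing in $\lambda\in(0,m)$. Moreover,
$D_\lambda(\infty)$ is nondecreasing.
\end{theorem}

Thus a stronger bias towards the root spreads harmonic measure at every order.
For instance, the quenched probability that $k\ge2$ independent walks exit
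through the same vertex of generation $n$ decays at a strictly larger
exponential rate. The question of \cite{LPP97} is the case $s=1$, which we obtain
as a limit of the inequalities for $s<1$.

The three theorems extend to supercritical trees with leaves, conditioned to
survive. Indeed, $\mu$ is then the harmonic measure of the subtree of vertices
with infinitely many descendants. This subtree is a marked Galton--Watson tree
without leaves and with the same mean $m$, and $\Psi$ is computed on it. On the
other hand, the weights have to be constant in Theorems \ref{main} and
\ref{renyi}.

\begin{proposition}\label{counter}
On the binary tree, let the weights be independent and uniform on
$\{\frac1{2\lambda},\frac3{2\lambda}\}$, with $0<\lambda<2$. For every
$s\in(0,1)$,
$\liminf_{\lambda\downarrow0}D_\lambda(s)>\limsup_{\lambda\uparrow2}D_\lambda(s)$.
\end{proposition}

We do not treat negative moments, and we do not prove strict monotonicity at
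order $\infty$.

The proof of Theorem \ref{main} adds the resistance of an edge continuously.
This turns the recursion for the moments into a parabolic equation. We then take
as space variable the value of the Laplace transform of the conductance. In this
variable the branching step does not depend on $\lambda$, and the coefficients of
the equation are monotone in $\lambda$. Laplace transforms of conductances were
used before, for instance by Curien and Le Gall \cite{CLG}. The Poisson--Gamma
kernels below are those of the Ray--Knight theorems. The comparison in Lemma
\ref{order} is in the spirit of the steepness argument of Kolmogorov, Petrovskii
and Piskunov \cite{KPP}, and uses total positivity \cite{Kar}.

\medskip
Theorem \ref{general} is proved in Section 2. Section 3 sets up the comparison
between two biases. Sections 4 and 5 prove Theorem \ref{main} for $s<1$ and
$s>1$. Theorem \ref{renyi} is deduced in Section 6, and Proposition \ref{counter}
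is proved in Section 7. Section 8 contains the proof of Lemma \ref{order}.

\section{The general case, and the proof of Theorem \ref{general}}

\subsection{Basic facts about hitting probabilities}

For $x\in\T$, let
\[
\beta(x):=P^x_\omega(T_{\pa x}=\infty),\qquad
C(x):=\sum_{i\le\nu(x)}A(x_i)\beta(x_i),\qquad
g(x):=\prod_{e<y\le x}\frac{A(y)}{1+C(\pa y)}.
\]
We write $\beta=\beta(e)$ and $C=C(e)$. By transience, $\beta>0$ almost surely.
The Markov property gives $\beta(x)=C(x)/(1+C(x))$ and
$\mu(x_i)=\mu(x)A(x_i)\beta(x_i)/C(x)$. Observe that $p(x)$ only depends on the
vectors $V(y)$ with $y\notin\T_x$.

\begin{lemma}\label{basic}
For every $x\in\T$,
\begin{equation}\label{sandwich}
\beta(x)p(x)\le\beta(x)g(x)=\beta(e)\mu(x)\le p(x).
\end{equation}
The limit in \eqref{defPsi} exists, and $a_n(s)\le\ee^{n\Psi(s)}$ for all $n$.
The function $\Psi$ is finite, convex, continuous and nonincreasing on
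$[0,\infty)$, with $\Psi(0)=\ln m$ and $\Psi(1)=0$.
\end{lemma}

\pf The equality in \eqref{sandwich} follows by multiplying the ratios
$\mu(y)/\mu(\pa y)$ along the path to $x$. Each visit to $\pa e$ restarts the
walk from $e$. Hence $\beta(e)\mu(x)$ is the probability that the walk avoids
$\pa e$ and ends in $\T_x$. This event implies $T_x<T_{\pa e}$. It occurs if the
walk reaches $x$ before $\pa e$ and then stays in $\T_x$. This gives the two
inequalities.

For $x\le y$, we have $p(y)\ge p(x)P_\omega^x(T_y<T_{\pa x})$. The first factor
does not depend on $\T_x$, and the second depends only on $\T_x$. Therefore
$a_{n+k}\ge a_na_k$, and $\Psi=\sup_n\frac1n\ln a_n\le\ln m$. As a supremum of
continuous convex nonincreasing functions which equal $\ln m$ at $0$, the
function $\Psi$ is convex, nonincreasing and continuous. Summing
\eqref{sandwich} over $|x|=n$ yields $\E[\beta]\le a_n(1)\le1$, so that
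$\Psi(1)=0$.\eop

Since $a_1(r)\ge c\eta^r$ for some $c,\eta>0$, we have $0\le\alpha_*<\infty$.
From $\alpha s+\Psi(s)\ge(\alpha-\alpha_*)s$ and $\Psi(0)>0$, we see that
$\Psi^*$ is positive on $(\alpha_*,\infty)$. It is also concave, continuous and
nondecreasing there.

\subsection{Upper bounds}

By Lemma \ref{basic},
$\E[\sum_{|x|=n}(\beta(e)\mu(x))^r]\le\ee^{n\Psi(r)}$. The Borel--Cantelli lemma
shows that almost surely, for all rational $r\ge0$,
\begin{equation}\label{upper}
\limsup_{n\to\infty}\frac1n\ln\sum_{|x|=n}\mu(x)^r\le\Psi(r).
\end{equation}
For $0<r\le s$, both $(\sum\mu(x)^s)^{r/s}$ and $\max\mu(x)^r$ are at most
$\sum\mu(x)^r$. This gives the upper bounds in (a), and the emptiness in (b).

Let $\alpha'>\alpha>\alpha_*$. By \eqref{upper}, at most
$\ee^{n(\alpha'r+\Psi(r)+o(1))}$ vertices of generation $n$ satisfy
$\mu(x)\ge\ee^{-n\alpha'}$. Every ray of either set in (b) passes through such a
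vertex for infinitely many $n$. The dimension of both sets is thus at most
$\alpha'r+\Psi(r)$, and hence at most $\Psi^*(\alpha)$.

\subsection{Lower bounds}

\begin{lemma}\label{thick}
Let $\alpha>\alpha_*$ and $0<\delta<\Psi^*(\alpha)$. Almost surely, there are a
number $c>0$ and a set $F\subset\partial\T$ of Hausdorff dimension greater than
$\delta$ such that $\mu(\xi_n)\ge c\,\ee^{-n\alpha}$ for all $\xi\in F$ and
$n\ge0$.
\end{lemma}

\pf If the property holds for some subtree $\T_x$, it holds for $\T$, because
$\mu(\cdot)/\mu(x)$ is the harmonic measure of $\T_x$. The subtrees rooted in a
given generation are independent, and their number tends to infinity. It is
therefore enough to prove the property with positive probability. Fix
$\alpha'\in(\alpha_*,\alpha)$ and $\delta<\delta'<\Psi^*(\alpha')$.

Let $\tau_n$ be the hitting time of generation $n$. For $k\ge1$, set
\[
p_k(x):=P^e_\omega\big(T_x<T_{\pa e}\wedge\tau_{|x|+k}\big),\qquad
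a_{n,k}(s):=\E\Big[\sum_{|x|=n}p_k(x)^s\Big].
\]
The variable $p_k(x)$ depends only on the $V(y)$ with $y\notin\T_x$ and
$|y|<|x|+k$. Like $p$, it is supermultiplicative along paths, and it increases to
$p(x)$ with $k$. Hence $\Psi_j:=2^{-j}\ln a_{2^j,j}$ increases to $\Psi$. By
Dini's theorem the convergence is locally uniform. The $\Psi_j$ are convex and
$\alpha's+\Psi(s)\to\infty$, so $\inf_{s\ge0}\{\alpha's+\Psi_j(s)\}$ tends to
$\Psi^*(\alpha')$. We can thus fix $\ell$ and $k$ with
\[
\inf_{s\ge0}\Big\{\alpha's+\frac1\ell\ln a_{\ell,k}(s)\Big\}>\delta'.
\]

Let $Y_1,Y_2,\dots$ be i.i.d., with
$\E[h(Y_1)]=m^{-\ell}\,\E[\sum_{|x|=\ell}h(-\ln p_k(x))]$ for all $h\ge0$. Take
$n=j\ell$ and cut each path into blocks of length $\ell$. The mean number of
vertices $x$ of generation $n$ with $p_k(x)\ge\ee^{-n\alpha'}$ is at least $m^n$
times the probability that $Y_1+\dots+Y_j\le n\alpha'$. By Cram\'er's theorem
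\cite[Section 2.2]{DZ}, it is at least $\ee^{n\delta'}$ when $j$ is large.

For $|x|=n$, let $\hat x$ be the descendant of $x$ obtained by taking the first
child $k$ times. We say that $\hat x_1$ is \emph{selected} if
\begin{itemize}
\item $p_k(x)\ge\ee^{-n\alpha'}$;
\item $\nu(\hat x)\ge2$, $\beta(\hat x_2)\ge\eta$, and the products of the
transition probabilities along the paths from $x$ to $\hat x_1$ and from $x$ to
$\hat x_2$ are both at least $\eta$.
\end{itemize}
The second condition depends only on $\T_x$. We fix $\eta$ so that it has
positive probability; this probability does not depend on $n$. Let $N:=n+k+1$.
For $j$ large, the mean number of selected vertices exceeds $\ee^{N\delta}$, and
$\eta\ee^{-n\alpha'}\ge\ee^{-N\alpha}$.

The selection does not involve the subtrees rooted at the vertices $\hat x_1$.
Repeating it in the subtree of each selected vertex therefore gives an embedded
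Galton--Watson tree. With positive probability it is infinite, and its rays form
a set $F$ of dimension greater than $\delta$ in $\partial\T$, by the formula for
the dimension of a Galton--Watson boundary \cite{Ly90}.

Let $\xi\in F$ and $y=\xi_{iN}$. Then $p(y)\ge\ee^{-iN\alpha}$. Since $y$ has a
selected descendant $\hat x_1$, the walk started at $y$ can escape through the
sibling $\hat x_2$. This gives $\beta(y)\ge\eta\ee^{-N\alpha}$. By
\eqref{sandwich}, $\mu(y)\ge\eta\ee^{-(i+1)N\alpha}$. As $\mu(\xi_n)$ is
nonincreasing in $n$, the lemma follows.\eop

\noindent{\it Proof of Theorem \ref{general}.} We apply Lemma \ref{thick} to all
rational $\alpha$ and $\delta$. This gives the lower bound in (b), and the one
for the maximum. A set of dimension greater than $\delta$ meets at least
$\ee^{n\delta}$ vertices of generation $n$ for all large $n$. Hence
\[
\liminf_{n\to\infty}\frac1n\ln\sum_{|x|=n}\mu(x)^s\ge
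\sup_{\alpha>\alpha_*}\{\Psi^*(\alpha)-s\alpha\}.
\]
It remains to see that the right side is at least $\Phi(s)$. Let $r$ minimize
$\Psi(r)/r$ on $(0,s]$. If $r<s$, convexity shows that $r$ is a minimizer on
$(0,\infty)$. Then $\Phi(s)=-s\alpha_*$, and we let $\alpha\downarrow\alpha_*$.
If $r=s$, put $\alpha_0:=-\Psi'(s-)$. Then
$\Psi^*(\alpha_0)=\alpha_0s+\Psi(s)$, which is nonnegative by minimality. Thus
$\alpha_0\ge\alpha_*$, and we let $\alpha\downarrow\alpha_0$.\eop

\section{Technical results}

In Sections 3 to 6, the weights are equal to $1/\lambda$ with $0<\lambda<m$, and
$\nu$ is not constant. Then $C=\lambda^{-1}\sum_{i\le\nu}\beta(e_i)$ is
integrable and not constant. Comparison with the walk on a half-line gives
$\beta\ge1-\lambda$. We fix $s>0$ with $s\ne1$.

\subsection{Growth rates}

For $\kappa\in\{1,s\}$, let
\[
W_n:=\sum_{|x|=n}\beta(x)^\kappa g(x)^s,\qquad M_n:=\E[W_n].
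\]
These moments are finite since $g(x)\le\lambda^{-|x|}$. When $\kappa=1$, we write
$b_n$ or $b_n(s,\lambda)$ for $M_n$.

\begin{lemma}\label{rates}
{\rm (i)} We have $M_n\ge\E[\beta^\kappa]\,a_n(s)$, and
$\frac1n\ln b_n\to\Psi_\lambda(s)$.

{\rm (ii)} We have $\ee^{\Psi_\lambda(s)}\ge q_1(\lambda\vee1)^{-s}$. The
inequality is strict if $\lambda<1$.
\end{lemma}

\pf (i) The first claim follows from $g\ge p$ and the independence of $p(x)$ and
$\beta(x)$. If $s<1$, then $\beta(x)g(x)^s\le p(x)^s$ by \eqref{sandwich}, so
$b_n\le a_n(s)$. If $s>1$, then $\beta(x)g(x)^s\le p(x)g(x)^{s-1}$. It is enough
to show that $g(x)\le c(n+1)p(x)$ for $|x|=n\ge1$.

For $\lambda<1$, use $g(x)\le p(x)/\beta(x)\le p(x)/(1-\lambda)$. Suppose that
$\lambda\ge1$. Decomposing at the last jump from $\pa x$ to $x$ and using
\eqref{sandwich}, we see that $g(x)$ is the mean number of such jumps before
$T_{\pa e}$. The probability of reaching $x$ from $\pa x$ before $\pa e$ is at
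most the same probability for the walk restricted to the path from $\pa e$ to
$x$. The latter equals
\[
\frac{1+\dots+\lambda^{n-1}}{1+\dots+\lambda^n}\le\frac n{n+1}.
\]
Hence $g(x)\le(n+1)p(x)$.

(ii) We may suppose that $q_1>0$. With probability $q_1^n$, the first $n$
generations form a path, whose endpoint has
$p(x)=(1+\dots+\lambda^n)^{-1}$. This gives the inequality. Now let $\lambda<1$,
and pick $k\ge2$ with $q_k>0$. Consider the vertices of generation $n$ whose
strict ancestors all have one child, except one which has $k$ children. Their
mean number is $nkq_kq_1^{n-1}$, and each has
$p(x)\ge(1-\lambda)^2/(\lambda+k)$. So $a_n(s)>q_1^n$ for large $n$, while
$a_n(s)\le\ee^{n\Psi_\lambda(s)}$.\eop

\subsection{Laplace transforms of the conductance}

For $t\in[0,1]$ and $\theta\ge0$, put
\[
\beta_t:=\frac C{1+tC},\qquad u_t(\theta):=\E\big[\ee^{-\theta\beta_t}\big].
\]
Thus $\beta_0=C$ and $\beta_1=\beta$. Primes denote derivatives in $\theta$. The
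identity $\partial_t\beta_t=-\beta_t^2$ and the branching property give
\begin{equation}\label{ueq}
\partial_tu_t=\theta u_t'',\qquad u_0(\lambda\theta)=f(u_1(\theta)).
\end{equation}
The function $u_t$ is a decreasing bijection from $[0,\infty)$ to $(0,1]$. Let
$\theta_t(z)$ be its inverse. For $z\in(0,1)$, define
\[
\chi_t(z):=\theta\,|u_t'(\theta)|,\qquad
\sigma_t(z):=\theta\,u_t'(\theta)^2,\qquad\text{where }\theta=\theta_t(z).
\]
From now on, $0<\lambda_1<\lambda_2<m$ are fixed, and a superscript $(i)$ refers
to $\lambda_i$.

\begin{lemma}\label{order}
For each $t\in[0,1]$, the ratio $\theta^{(2)}_t(z)/\theta^{(1)}_t(z)$ is at least
$1$ and is nonincreasing in $z\in(0,1)$.
\end{lemma}

\pf See Section 8.\eop

We have $\partial_z\ln\theta_t=-1/\chi_t$ and $\sigma_t=\chi_t^2/\theta_t$.
Also, $\theta_t(z)\sim(1-z)/\E[\beta_t]$ as $z\uparrow1$. The lemma therefore
implies
\begin{equation}\label{coeff}
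\chi_t^{(1)}\ge\chi_t^{(2)},\qquad
\frac{\sigma_t^{(1)}}{\sigma_t^{(2)}}\ge\frac{\theta_t^{(2)}}{\theta_t^{(1)}}
\ge\frac{\E[\beta_t^{(1)}]}{\E[\beta_t^{(2)}]}\ge c_1>1.
\end{equation}
For the last step, note that $\beta^{(1)}\ge\beta^{(2)}$ by Rayleigh's principle,
so that $C^{(1)}>C^{(2)}$. The ratio of the means is then continuous and greater
than $1$ on $[0,1]$.

\subsection{An equation for the moments}

For $n\ge1$ and $t\in[0,1]$, and also for $(n,t)=(0,1)$, let
\[
F_{n,t}(\theta):=\E\Big[\Big(\frac{1+C}{1+tC}\Big)^sW_n\,\ee^{-\theta\beta_t}\Big],
\qquad
I_{n,t}(\theta):=\int_0^\theta y^{s-1}F_{n,t}(y)\dd y .
\]
We write $I_n:=I_{n,1}$. Since $F_{n,1}$ decreases from $M_n$,
\begin{equation}\label{atzero}
I_n(\theta)\le M_n\theta^s/s,\qquad
I_n(\theta)\sim M_n\theta^s/s\quad\text{as }\theta\downarrow0.
\end{equation}
For $n\ge1$, the variable $\lambda^s(1+C)^sW_n$ is the sum of the copies of
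$W_{n-1}$ attached to the children of the root. In particular $F_{n,t}$ is
bounded, and
\begin{equation}\label{Fglue}
F_{n,0}(\lambda\theta)=\lambda^{-s}f'(u_1(\theta))\,F_{n-1,1}(\theta).
\end{equation}
For $t>0$ we have $\beta_t\le1/t$, and differentiation gives
$\partial_tF_{n,t}=\theta F_{n,t}''+sF_{n,t}'$. Multiplying by $\theta^{s-1}$ and
integrating, we obtain
\begin{equation}\label{Ieq}
\partial_tI_{n,t}=\theta^sF'_{n,t}=\cL I_{n,t},\qquad
\cL:=\theta\,\partial_\theta^2+(1-s)\,\partial_\theta .
\end{equation}

We now use $z=u_t(\theta)$ as the space variable. For any smooth function
$h(t,z)$, the chain rule and \eqref{ueq} give
\begin{equation}\label{change}
(\partial_t-\cL)\big[h(t,u_t(\theta))\big]=\big[(\partial_t-\cA_t)h\big](t,u_t(\theta)),
\qquad
\cA_t:=\sigma_t\Big(\partial_z^2+\frac{s-1}{\chi_t}\,\partial_z\Big).
\end{equation}
Let $\hat I_{n,t}(z):=I_{n,t}(\theta_t(z))$. This function is decreasing in $z$,
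and $\partial_t\hat I_{n,t}=\cA_t\hat I_{n,t}$. By \eqref{Fglue},
$I_{n,0}(\lambda\theta)=\int_0^\theta f'(u_1(y))\dd I_{n-1}(y)$. After an
integration by parts, this reads
\begin{equation}\label{glue}
\hat I_{n,0}(f(z))=f'(z)\,\hat I_{n-1,1}(z)+\int_z^1\hat I_{n-1,1}(y)f''(y)\dd y .
\end{equation}
The bias does not appear in \eqref{glue}.

Finally, let $G_{n,t}:=F_{n,t}/|u_t'|$. Then
$\partial_z\hat I_{n,t}=-\theta^{s-1}G_{n,t}(\theta)$ at $\theta=\theta_t(z)$.
One more derivative gives
\begin{equation}\label{AI}
\cA_t\hat I_{n,t}(z)=\theta^sF_{n,t}(\theta)\,(\ln G_{n,t})'(\theta),\qquad
\theta=\theta_t(z).
\end{equation}
The next lemma gives the sign of this expression. Let $\varsigma$ denote the sign
of $s-1$.

\begin{lemma}\label{sign}
Let $\kappa=1$. Then $\varsigma\,G_{n,t}$ is nondecreasing for all $n$ and $t$.
For every $L\ge1$ there is $c_2>0$ such that
\[
\varsigma\,(\ln G_{n,t})'(\theta)\ge c_2\qquad
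\text{for all }n\ge1,\ t\in[\tfrac12,1],\ \theta\in(0,L].
\]
For $s\in[\frac12,1)$, we can take $c_2=c_3(1-s)$ with $c_3>0$ independent of
$s$.
\end{lemma}

\pf We argue by induction on $n$. We have $G_{0,1}=1$. By \eqref{ueq} and
\eqref{Fglue}, $G_{n,0}(\lambda\theta)=\lambda^{1-s}G_{n-1,1}(\theta)$. We may
therefore assume that $\varsigma\,G_{n,0}$ is nondecreasing.

Let $t>0$. Let $Q(\theta,\cdot)$ be the law of $t$ times a Gamma variable of
shape $s+N$, where $N$ is Poisson with mean $\theta/t$. For $c\ge0$,
\[
\int\ee^{-cy}\,Q(\theta,\mathrm dy)=(1+tc)^{-s}\,\ee^{-\theta c/(1+tc)}.
\]
Hence $F_{n,t}=QF_{n,0}$, and
\begin{equation}\label{factor}
G_{n,t}=\frac{Q\big(G_{n,0}|u_0'|\big)}{Q\big(|u_0'|\big)}\;k_t,\qquad
k_t(\theta):=\frac{\E\big[(1+tC)^{1-s}\beta_t\ee^{-\theta\beta_t}\big]}
{\E\big[\beta_t\ee^{-\theta\beta_t}\big]} .
\end{equation}
The Poisson and Gamma families have monotone likelihood ratios, hence so does
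their composition $Q$. It follows that the probability measure proportional to
$|u_0'(y)|Q(\theta,\mathrm dy)$ increases stochastically with $\theta$. The first
factor in \eqref{factor} is the mean of $G_{n,0}$ under this measure. It is
therefore monotone in the required direction.

For the second factor, note that $(1+tC)^{1-s}=(1-t\beta_t)^{s-1}$. Thus
\[
k_t'(\theta)=-\mathrm{Cov}\big(\beta_t,\,(1-t\beta_t)^{s-1}\big),
\]
the covariance being taken under the law with density proportional to
$\beta_t\ee^{-\theta\beta_t}$. As $\beta_t$ is not constant,
$\varsigma\,k_t'>0$. This completes the induction and shows that
$\varsigma(\ln G_{n,t})'\ge\varsigma(\ln k_t)'$. The right side is positive and
continuous on $[\frac12,1]\times[0,L]$, which gives $c_2$.

If $s<1$, the derivative of $b\mapsto(1-tb)^{s-1}$ is at least $(1-s)t$. So
$|k_t'|\ge(1-s)\,t\,\mathrm{Var}(\beta_t)$. On the same compact set, $k_t$ is at
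most a constant times $\E[1+C]$, uniformly in $s$. This proves the last
claim.\eop

\subsection{Comparison of two biases}

We introduce three positive linear operators. They act on measurable functions
$h$ on $[0,\infty)$ for which $|h(\theta)|/\theta^s$ is bounded and $h(0)=0$.
Let $(Y_r)$ be the diffusion with generator $\cL$, absorbed at $0$; it is a
squared Bessel process up to a constant time change. Writing $u=u_1^{(2)}$, set
\begin{align*}
\cP h(\theta)&:=E\big[h(Y_1)\,\big|\,Y_0=\theta\big],\\
\cR h(\lambda_2\theta)&:=f'(u(\theta))\,h(\theta)
+\int_0^\theta h(y)\,f''(u(y))\,|u'(y)|\dd y,\qquad \cK:=\cP\cR.
\end{align*}

\begin{lemma}\label{ito}
Let $h_t(\theta)$ be continuous on $[0,1]\times[0,\infty)$, with
$|h_t(\theta)|\le c\,\theta^s$. Suppose that on $(0,1)\times(0,\infty)$ it is of
class $C^{1,2}$ and satisfies $(\partial_t-\cL)h\ge0$. Then $h_1\ge\cP h_0$.
\end{lemma}

\pf By It\^o's formula, $h_{1-r}(Y_r)$ is a local supermartingale until $Y$ is
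absorbed, and it vanishes afterwards. It is dominated by
$c\sup_{r\le1}Y_r^s$, which is integrable. It is therefore a supermartingale on
$[0,1]$.\eop

Applying the lemma to $\pm\theta^s$ shows that $\cP$ fixes the function
$\theta^s$. Applying it to $\pm I^{(2)}_{n,t}$, and using \eqref{glue}, gives
\begin{equation}\label{I2}
I_n^{(2)}=\cK^nI_0^{(2)}\qquad\text{for either value of }\kappa.
\end{equation}

For the bias $\lambda_1$ we always take $\kappa=1$, and we write
$b_n=b_n(s,\lambda_1)$. We transport its moments to the scale of $\lambda_2$ by
setting
\[
J_{n,t}(\theta):=\hat I^{(1)}_{n,t}\big(u_t^{(2)}(\theta)\big),\qquad J_n:=J_{n,1}.
\]
Equation \eqref{glue} says that $J_{n+1,0}=\cR J_n$. By Lemma \ref{order},
$\theta_t^{(1)}(u_t^{(2)}(\theta))\le\theta$. So $J_{n,t}(\theta)/\theta^s$ is
bounded, and by \eqref{atzero},
\begin{equation}\label{Jzero}
J_n(\theta)\le b_n\frac{\theta^s}s,\qquad
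J_n(\theta)\sim b_n\Big(\frac{\E[\beta^{(2)}]}{\E[\beta^{(1)}]}\Big)^s\frac{\theta^s}s
\quad\text{as }\theta\downarrow0.
\end{equation}
Fix a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ on
$[0,\frac12]$ and to $0$ on $[1,\infty)$. Let
\[
B_L(\theta):=\theta^s\zeta(\theta/L),\qquad H(\theta):=\theta^s\wedge1.
\]

\begin{proposition}\label{compare}
For every $L\ge1$ there is $\varepsilon>0$ such that for all $n\ge0$,
\[
\varsigma\,(J_{n+1}-\cK J_n)\ge\varepsilon\,b_{n+1}B_L .
\]
For $s\in[\frac12,1)$, we can take $\varepsilon=c_4(1-s)$ with $c_4>0$
independent of $s$.
\end{proposition}

\pf Write $\hat I=\hat I^{(1)}_{n+1,t}$. By \eqref{change},
$(\partial_t-\cL)J_{n+1,t}(\theta)$ is the value at $z=u_t^{(2)}(\theta)$ of
\[
\big(\cA^{(1)}_t-\cA_t^{(2)}\big)\hat I
=\Big(1-\frac{\sigma_t^{(2)}}{\sigma_t^{(1)}}\Big)\cA_t^{(1)}\hat I
+(s-1)\,\sigma_t^{(2)}\Big(\frac1{\chi_t^{(1)}}-\frac1{\chi_t^{(2)}}\Big)\partial_z\hat I .
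\]
Both terms are nonnegative after multiplication by $\varsigma$. For the first,
this follows from \eqref{coeff}, \eqref{AI} and Lemma \ref{sign}. For the second,
it follows from \eqref{coeff} and $\partial_z\hat I<0$.

Suppose now that $t\ge\frac12$ and $\theta\le L$, and let
$\vartheta:=\theta_t^{(1)}(z)\le\theta$. Since $\beta\le\beta_t\le2$, we have
$F^{(1)}_{n+1,t}(\vartheta)\ge\ee^{-2L}b_{n+1}$. By the same bounds and the
convexity of $u_1^{(2)}$,
\[
2\vartheta\ge1-z\ge1-u_1^{(2)}(\theta)\ge\frac\theta L\big(1-u_1^{(2)}(L)\big).
\]
Using \eqref{coeff}, \eqref{AI} and Lemma \ref{sign} again for the first term, we
find
\begin{equation}\label{gain}
\varsigma\,(\partial_t-\cL)J_{n+1,t}(\theta)\ge
c_5c_2\,b_{n+1}\,\theta^s\,\mathbf 1_{\{t\ge1/2,\ \theta\le L\}}
\end{equation}
for all $t\in(0,1)$ and $\theta>0$.

For smooth $k$, we have $\cL(\theta^sk)=\theta^s(\theta k''+(1+s)k')$. Hence the
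function $Z_t(\theta):=((2t-1)^+)^2B_L(\theta)$ satisfies
\[
|(\partial_t-\cL)Z|\le c_6\,\theta^s\,\mathbf 1_{\{t\ge1/2,\ \theta\le L\}}.
\]
The constants $c_5$ and $c_6$ can be chosen uniformly for $s\in[\frac12,1)$. Take
$\varepsilon:=c_5c_2/c_6$. By \eqref{gain}, Lemma \ref{ito} applies to
$\varsigma J_{n+1,t}-\varepsilon b_{n+1}Z_t$. Since $Z_0=0$, $Z_1=B_L$ and
$J_{n+1,0}=\cR J_n$, this is the claim.\eop

\section{Proof of Theorem \ref{main}: the case $s<1$}

We take $\kappa=1$ for both biases, and prove an inequality which holds in every
generation. Let
\[
\bar b_n(s,\lambda):=\frac{b_n(s,\lambda)}{\E[\beta]^s\;\E[\beta^{1-s}]}\,.
\]

\begin{proposition}\label{finite}
Let $0<s<1$. There is $\varepsilon'>0$ such that for all $n\ge0$,
\[
(1+\varepsilon')^n\,\bar b_{n+1}(s,\lambda_1)\le\bar b_{n+1}(s,\lambda_2).
\]
For $s\in[\frac12,1)$, we can take $\varepsilon'=c_7(1-s)$ with $c_7>0$
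independent of $s$.
\end{proposition}

\pf The constants $c_8$ and $c_9$ below can be chosen uniformly for
$s\in[\frac12,1)$. By Lemma \ref{sign}, $G_{n,1}$ is nonincreasing, so that
$F_{n,1}\le b_n|u_1'|/\E[\beta]$ for the bias $\lambda_1$. Moreover,
\begin{equation}\label{mellin}
\int_0^\infty y^{s-1}|u_1'(y)|\dd y=\Gamma(s)\,\E[\beta^{1-s}].
\end{equation}
Together with \eqref{Jzero}, this bounds $J_n$ by a constant times $b_nH$. For
nonnegative nondecreasing $h$ we have
$\cR h(\lambda_2\theta)\le m\,h(\theta)$. Therefore $\cR J_n\le c_8b_nH$.

We also have $\cR B_1\ge c_9H$. Indeed, for $\theta\le\frac12$ the first term in
$\cR B_1(\lambda_2\theta)$ is at least $f'(u(\frac12))\theta^s$. For
$\theta\ge\frac12$ the integral is at least its value at $\frac12$, which is
positive because $f''>0$ on $(0,1)$.

Apply $\cR$ to the inequality of Proposition \ref{compare} with $L=1$. With
$\varepsilon':=\varepsilon c_9/c_8$, we get
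\[
\cR J_{n+1}\le\cR\cK J_n-\varepsilon b_{n+1}\cR B_1
\le\cR\cK J_n-\varepsilon'\,\cR J_{n+1}.
\]
Applying $\cP$ gives $(1+\varepsilon')\cK J_{n+1}\le\cK(\cK J_n)$. By induction,
and since $J_{n+1}\le\cK J_n$,
\begin{equation}\label{iterate}
(1+\varepsilon')^nJ_{n+1}\le\cK^{n+1}J_0 .
\end{equation}

We now compare the initial data. As $G_{0,1}=1$, we have
$\hat I^{(i)}_{0,1}(z)=\int_z^1\theta_1^{(i)}(y)^{s-1}\dd y$. By Lemma
\ref{order}, the ratio of the integrand for $i=1$ to the one for $i=2$ is
nonincreasing in $y$. So $\hat I^{(1)}_{0,1}/\hat I^{(2)}_{0,1}$ is at most its
limit at $z=0$. By \eqref{mellin}, this means that
\[
J_0\le K\,I_0^{(2)},\qquad K:=\E\big[(\beta^{(1)})^{1-s}\big]\big/\E\big[(\beta^{(2)})^{1-s}\big].
\]
By \eqref{iterate} and \eqref{I2},
$(1+\varepsilon')^nJ_{n+1}\le K\,I^{(2)}_{n+1}$. Divide by $\theta^s$ and let
$\theta\downarrow0$. In view of \eqref{atzero} and \eqref{Jzero}, the proposition
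follows.\eop

By Lemma \ref{rates}(i), we conclude that
$\Psi_{\lambda_1}(s)+\ln(1+\varepsilon')\le\Psi_{\lambda_2}(s)$.\ $\Box$

\section{Proof of Theorem \ref{main}: the case $s>1$}

The functions $J_n$ may now be unbounded, whereas the gain in Proposition
\ref{compare} has compact support. We use a Lyapunov function to control large
values of $\theta$. Let $\rho_1:=\exp\Psi_{\lambda_1}(s)$.

\begin{lemma}\label{lyap}
There are a function $U$ with $H\le U\le\theta^s$, and constants $r\in(0,\rho_1)$,
$L\ge1$, $c_{10}$ and $c_{11}$, such that
\[
J_n\le c_{10}\,b_nU\quad\text{for all }n,\qquad\qquad \cK U\le rU+c_{11}B_L .
\]
\end{lemma}

\pf We take $U(\theta):=\theta^s\wedge\theta^\gamma$, where $\gamma\in(0,s]$ is
chosen so that $q_1\lambda_2^{-\gamma}<\rho_1$.

If $\lambda_2>1$, we choose $\gamma=s$. This is allowed by Lemma \ref{rates}(ii),
because $\lambda_2>\lambda_1\vee1$. The bound on $J_n$ is then \eqref{Jzero}.

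If $\lambda_2\le1$, then $\lambda_1<1$, and $\rho_1>q_1$ by Lemma
\ref{rates}(ii). We choose $\gamma$ small enough. Since
$\beta^{(1)}\ge1-\lambda_1$, we have
$F^{(1)}_{n,1}(\theta)\le b_n\ee^{-(1-\lambda_1)\theta}$. Hence $J_n$ is at most a
constant times $b_nH\le b_nU$.

Fix $q_1\lambda_2^{-\gamma}<r'<r<\rho_1$. We have
$\cR U(\lambda_2\theta)=\int_0^\theta f'(u(y))\dd U(y)$. As $y\to\infty$,
$f'(u(y))\to q_1$ and $U(y)\to\infty$. Therefore $\cR U/U$ tends to
$q_1\lambda_2^{-\gamma}$ at infinity, and $\cR U\le r'U+c_{11}H$ for some
$c_{11}$.

Both $U$ and $H$ are concave functions of $\theta^s$, and $\cP$ fixes $\theta^s$.
Jensen's inequality gives $\cP U\le U$ and $\cP H\le H$, so that
$\cK U\le r'U+c_{11}H$. Choose $L$ such that $c_{11}H\le(r-r')U$ on
$[L/2,\infty)$. Since $H\le B_L$ on $[0,L/2]$, the lemma is proved.\eop

Let $\varepsilon$ be given by Proposition \ref{compare} for this $L$. For
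$\rho>\rho_1$, Lemma \ref{rates}(i) allows us to define
\[
J:=\frac{\sum_{n\ge1}\rho^{-n}J_n}{\sum_{n\ge1}\rho^{-n}b_n}\le c_{10}U .
\]
Summing the inequalities $\cK J_n\le J_{n+1}-\varepsilon b_{n+1}B_L$ over
$n\ge0$ with weights $\rho^{-n}$, we obtain
$\cK J\le\rho J-\rho_1\varepsilon B_L$. Let $\delta:=\rho_1\varepsilon/c_{11}$
and $\tilde J:=J+\delta U$. By Lemma \ref{lyap},
\[
\cK\tilde J\le\rho J+\delta rU=\rho\tilde J-\delta(\rho-r)U\le(\rho-\eta)\tilde J,
\qquad\eta:=\frac{\delta(\rho_1-r)}{c_{10}+\delta}.
\]
The number $\eta\in(0,\rho_1)$ does not depend on $\rho$.

For the bias $\lambda_2$, we take $\kappa=s$. Then
\[
I_0^{(2)}(\theta)=\int_0^\theta y^{s-1}\,\E\big[(\beta^{(2)})^s\ee^{-y\beta^{(2)}}\big]\dd y
\le\frac{\theta^s}s\wedge\Gamma(s).
\]
So $I_0^{(2)}$ is at most a constant times $H$, and hence at most a constant
times $\tilde J$. By \eqref{I2},
$I_n^{(2)}(\theta)\le c_{12}(\rho-\eta)^n\theta^s$ for all $n$. We let
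$\theta\downarrow0$, and use \eqref{atzero} and Lemma \ref{rates}(i). This gives
$\exp\Psi_{\lambda_2}(s)\le\rho-\eta$. Letting $\rho\downarrow\rho_1$, we
conclude that $\Psi_{\lambda_2}(s)<\Psi_{\lambda_1}(s)$.\ $\Box$

\section{Proof of Theorem \ref{renyi}}

On $(0,1]$, the function $\Psi_\lambda$ is nonnegative and nonincreasing, so
$\Psi_\lambda(r)/r$ is nonincreasing. For $s<1$, this shows that
$D_\lambda(s)=\Psi_\lambda(s)/(1-s)$, and Theorem \ref{main} applies.

For $s>1$, the infimum defining $\Phi(s)$ can be restricted to $[1,s]$. As
$\Psi_{\lambda_1}(1)=0\ge\Psi_{\lambda_1}(s)$, it is attained for the bias
$\lambda_1$ at some $r>1$. Since $\Psi_{\lambda_2}(r)<\Psi_{\lambda_1}(r)$, we get
$D_{\lambda_2}(s)>D_{\lambda_1}(s)$. In the same way,
$D_\lambda(\infty)=-\inf_{r\ge1}\Psi_\lambda(r)/r$ is nondecreasing.

It remains to treat $s=1$. By \eqref{sandwich},
$b_n(s,\lambda)=\E[\beta\sum_{|x|=n}\mu(x)g(x)^{s-1}]$. As $s\uparrow1$, monotone
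convergence gives
\[
\frac{\ln\bar b_n(s,\lambda)}{1-s}\longrightarrow
h_n(\lambda)+\ln\E[\beta]-\E[\ln\beta],\qquad
h_n(\lambda):=\frac1{\E[\beta]}\,\E\Big[\beta\sum_{|x|=n}\mu(x)\ln\frac1{g(x)}\Big].
\]
The term $\E[\ln\beta]$ is finite by Theorem B. Proposition \ref{finite} then
yields
\begin{equation}\label{entropy}
h_{n+1}(\lambda_2)\ge h_{n+1}(\lambda_1)+c_7\,n-c_{13}.
\end{equation}
Along a ray, $\ln(1/g(\xi_n))=\sum_{k<n}\ln(\lambda(1+C(\xi_k)))$. The function
$\varrho$ of Theorem B satisfies
$\beta\,\E[\beta]\le\varrho(\lambda C)\le1$. By the upper bound,
$\ln(\lambda(1+C))$ is integrable under the stationary law. By the lower bound,
the law with density $\beta/\E[\beta]$ has a bounded density with respect to the
stationary law. The ergodic theorem in $L^1$ thus gives
$h_n(\lambda)/n\to D_\lambda(1)$. By \eqref{entropy},
$D_{\lambda_2}(1)\ge D_{\lambda_1}(1)+c_7$.\ $\Box$

\section{Proof of Proposition \ref{counter}}

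Write the weights as $\tilde A/\lambda$, with $\tilde A$ uniform on
$\{\frac12,\frac32\}$, and let
$w(t):=2\,\E[(\tilde A/2)^t]=(1/4)^t+(3/4)^t$. Since $w\ge1$ on $[0,1]$ and
$w(0)=2$, Theorem A shows that the walk is transient for $\lambda<2$. Fix
$s\in(0,1)$, so that $D_\lambda(s)=\Psi_\lambda(s)/(1-s)$.

By \eqref{sandwich}, $p(x)\le g(x)\le\prod_{e<y\le x}A(y)$. Hence
$\Psi_\lambda(s)\le\ln w(s)+s\ln(2/\lambda)$, which tends to $\ln w(s)$ as
$\lambda\uparrow2$.

For $\lambda<1$, every vertex satisfies $\beta(x)\ge1-\lambda$, so that
$p(x)\ge(1-\lambda)g(x)$. Moreover,
\[
\frac{A(x_i)}{1+C(x)}\ge\frac1{1+\lambda}\cdot
\frac{\tilde A(x_i)}{\tilde A(x_1)+\tilde A(x_2)} .
\]
The two weights below a vertex are equal with probability $\frac12$, and
otherwise $\tilde A(x_1)+\tilde A(x_2)=2$. It follows that
\[
\liminf_{\lambda\downarrow0}\Psi_\lambda(s)\ge\ln\frac{2^{1-s}+w(s)}2>\ln w(s),
\]
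because $w(s)<2^{1-s}$ by strict concavity.\ $\Box$

\section{Proof of Lemma \ref{order}}

For a positive random variable $X$, let $L_X(\theta):=\E[\ee^{-\theta X}]$. We
write $X\preceq Y$ if the ratio $L_Y^{-1}(z)/L_X^{-1}(z)$ is at least $1$ and is
nonincreasing in $z\in(0,1)$. Equivalently, $L_X\le L_Y$, and
\begin{equation}\label{star}
L_X(\theta)=L_Y(\theta')\quad\Longrightarrow\quad
L_X(r\theta)\le L_Y(r\theta')\ \text{ for all }r>1 .
\end{equation}
The main step is that this order is preserved by the map
$\phi(x):=x/(1+x)$.

\begin{lemma}\label{mobius}
If $X\preceq Y$, then $\phi(X)\preceq\phi(Y)$.
\end{lemma}

\pf Expanding $\exp(\theta/(1+X))$ in powers of $\theta$, we find
\[
L_{\phi(X)}(\theta)=\ee^{-\theta}+\int_0^\infty\pi(\theta,x)L_X(x)\dd x,\qquad
\pi(\theta,x):=\ee^{-\theta-x}\sum_{k\ge1}\frac{\theta^kx^{k-1}}{k!\,(k-1)!}.
\]
In particular $L_{\phi(X)}\le L_{\phi(Y)}$. For $r>1$, the ratio
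$\pi(r\theta,x)/\pi(\theta,x)$ is increasing in $x$. Indeed, up to a factor
depending only on $\theta$ and $r$, it is the mean of $r^k$ under a law on $k$
which increases stochastically with $x$.

Fix $\theta,\theta'>0$ with $L_{\phi(X)}(\theta)=L_{\phi(Y)}(\theta')=:z$, and let
$r>1$. As $c$ goes from $1$ to $\infty$, the quantity $L_{\phi(cY)}(\theta)$
decreases continuously from a value at least $z$ to $\ee^{-\theta}<z$. Choose
$c\ge1$ for which it equals $z$. We compare $\phi(X)$ with $\phi(cY)$, and then
$\phi(cY)$ with $\phi(Y)$.

Let $\Delta(x):=L_X(x)-L_Y(cx)$. Since $X\preceq Y$, there is
$x_0\in[0,\infty]$ such that $\Delta\ge0$ on $(0,x_0)$ and $\Delta\le0$ on
$(x_0,\infty)$. By the choice of $c$, $\int\pi(\theta,x)\Delta(x)\dd x=0$. If
$x_0\in\{0,\infty\}$, this forces $\Delta=0$. Otherwise,
\[
\int\pi(r\theta,x)\Delta(x)\dd x\le
\frac{\pi(r\theta,x_0)}{\pi(\theta,x_0)}\int\pi(\theta,x)\Delta(x)\dd x=0 .
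\]
In both cases,
\begin{equation}\label{step1}
L_{\phi(X)}(r\theta)\le L_{\phi(cY)}(r\theta).
\end{equation}

Next, let $v(y):=\ee^{-\theta\phi(cy)}$ and $\tilde v(y):=\ee^{-\theta'\phi(y)}$.
These functions are decreasing, and $\E[v(Y)]=\E[\tilde v(Y)]=z$. The ratio
$\phi(cy)/\phi(y)$ is nonincreasing. So either $v(Y)=\tilde v(Y)$ almost surely,
or there is $y_0\in(0,\infty)$ with $v\le\tilde v$ on $(0,y_0]$ and
$v\ge\tilde v$ on $[y_0,\infty)$. In the second case, convexity gives
\[
\tilde v^r-v^r\ge rv^{r-1}(\tilde v-v)\ge r\,v(y_0)^{r-1}(\tilde v-v)
\qquad\text{on }(0,\infty).
\]
In both cases $\E[v(Y)^r]\le\E[\tilde v(Y)^r]$, that is,
$L_{\phi(cY)}(r\theta)\le L_{\phi(Y)}(r\theta')$. Together with \eqref{step1},
this proves \eqref{star} for $\phi(X)$ and $\phi(Y)$.\eop

\noindent{\it Proof of Lemma \ref{order}.} Let $(X_j)$ be independent copies of
$X$, independent of $\nu$. The Laplace transform of
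$\lambda^{-1}\sum_{j\le\nu}X_j$ has inverse
$z\mapsto\lambda L_X^{-1}(f^{-1}(z))$. Since $\lambda_1<\lambda_2$, the relation
$X\preceq Y$ therefore implies
\begin{equation}\label{sum}
\frac1{\lambda_1}\sum_{j\le\nu}X_j\ \preceq\ \frac1{\lambda_2}\sum_{j\le\nu}Y_j .
\end{equation}

Let $\beta_{[k]}$ be the probability that the walk started at $e$ reaches
generation $k$ before $\pa e$. Then $\beta_{[0]}=1$, and $\beta_{[k+1]}$ is
distributed as $\phi(\lambda^{-1}\sum_{j\le\nu}X_j)$, where the $X_j$ are copies
of $\beta_{[k]}$. By \eqref{sum}, Lemma \ref{mobius} and induction,
$\beta_{[k]}^{(1)}\preceq\beta_{[k]}^{(2)}$ for every $k$.

As $k\to\infty$, $\beta_{[k]}$ decreases to $\beta>0$, and the inverses of the
Laplace transforms converge pointwise. Hence $\beta^{(1)}\preceq\beta^{(2)}$. By
\eqref{sum}, $C^{(1)}\preceq C^{(2)}$, which is the case $t=0$. The order is
unchanged when both variables are multiplied by the same constant. Since
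$\beta_t=t^{-1}\phi(tC)$, Lemma \ref{mobius} gives
$\beta_t^{(1)}\preceq\beta_t^{(2)}$ for $t\in(0,1]$.\ $\Box$

\end{document}
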